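\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fy}{\mathfrak y}
\newcommand{\sP}{\mathsf P}
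\newcommand{\sQ}{\mathsf Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\AP}{AP}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cusp}{cusp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The archimedean Zelevinsky classification]{The Zelevinsky classification over $\R$ and $\C$,\\ and multiplicity one for automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Derivatives of smooth representations of $GL(n,\R)$ and $GL(n,\C)$ were introduced in \cite{AGSa,AGSb}, where an archimedean analog of the Zelevinsky classification was left as an open problem.

In this paper we construct such a classification. The role of segments is played by the irreducible finite-dimensional representations. We prove that the highest derivative of an irreducible Casselman--Wallach representation, taken with ordinary coinvariants, is irreducible and is computed by shortening all the segments. We also prove that every irreducible representation has a unique degenerate Whittaker model, and that its restriction to the mirabolic subgroup has a unique irreducible subrepresentation.

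As an application we prove multiplicity one and strong multiplicity one in the full space of automorphic forms on $GL(n)$ over a number field, and we list the irreducible subrepresentations of this space.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field and $G_n=GL(n,F)$. For non-archimedean $F$, the theory of derivatives of \cite{BZ} leads to three theorems of Zelevinsky \cite{Zel}. The irreducible representations are indexed by multisegments. The highest derivative of an irreducible representation is irreducible. Every irreducible representation has a unique degenerate Whittaker model. For archimedean $F$, Aizenbud, Gourevitch and Sahi defined derivatives and proved that the highest one is exact and admissible \cite{AGSa,AGSb}. They obtained the last two theorems for unitary representations, and in \cite[\S 1.1]{AGSa} they raised the problem of finding an archimedean Zelevinsky classification. We prove all three theorems for arbitrary irreducible representations.

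From now on $F$ is $\R$ or $\C$, and $\nu=|\det|_F$, where $|z|_\C=z\bar z$. Representations of $G_n$ are Casselman--Wallach representations. Let $P_n=G_{n-1}\ltimes V_n$ be the mirabolic subgroup, and let $\psi$ be the standard non-trivial character of $V_n$. For a representation $\rho$ of $P_n$ put
$$\Phi(\rho):=\nu^{-1/2}\otimes\rho_{V_n,\psi},\qquad \Psi_0(\rho):=\nu^{-1/2}\otimes\rho_{V_n},\qquad E^j:=\Phi^{j-1},$$
where the coinvariants are the maximal Hausdorff ones. The annihilator variety of an irreducible representation $\pi$ of $G_n$ is described by a partition $\AP(\pi)$ of $n$, whose largest part $d$ is the \emph{depth} of $\pi$. The \emph{highest derivative} of $\pi$ is the representation
$$\pi^-:=\Psi_0(E^d(\pi))$$
of $G_{n-d}$. Up to a twist this is $B^d(\pi)$ in the notation of \cite{AGSa}. The functor $\Psi_0$ cannot be omitted in the next theorem: for finite-dimensional $\pi$ we have $d=1$ and $E^1(\pi)=\pi$.

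\begin{introthm}\label{thm:Irr}
The highest derivative of an irreducible representation of $G_n$ is irreducible.
\end{introthm}

Call a character of $F^\times$ \emph{polynomial} if it is $x\mapsto x^p$ (for $F=\R$) or $z\mapsto z^p\bar z^q$ (for $F=\C$), with $p,q\in\Z_{\ge0}$. A \emph{segment} of length $l\geq 1$ is a sequence $\Delta=(\chi_1,\dots,\chi_l)$ of characters of $F^\times$ such that each $\nu^{-1}\chi_j\chi_{j+1}^{-1}$ is polynomial. Segments of length $l$ correspond bijectively to irreducible finite-dimensional representations $\la\Delta\ra\subset\chi_l\times\cdots\times\chi_1$ of $G_l$. For a \emph{multisegment}, that is, a multiset $\fm=\{\Delta_1,\dots,\Delta_d\}$ of segments, put
$$\zeta(\fm):=\la\Delta_1\ra\times\cdots\times\la\Delta_d\ra .$$
The \emph{$j$-th row} of $\fm$ is the multiset of the $j$-th terms of its segments. The sizes of the rows form a partition $\lambda(\fm)$. Deleting the first row gives a multisegment $\fm^-$.

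We attach to a character $\chi$ two coordinates $(a,b)$. If $F=\C$ they are defined by $\chi(z)=z^a\bar z^b$. If $F=\R$ and $\chi=|\cdot|^a\operatorname{sgn}^\epsilon$, then $b:=a+\epsilon\in\C/2\Z$. The \emph{support} of a multiset of characters is the pair formed by the multiset of its $a$'s and the multiset of its $b$'s.

\begin{introthm}\label{thm:Class}$ $
\begin{enumerate}
\item There is a unique family of irreducible representations $Z(\fm)$, indexed by multisegments, such that $Z(\fm)$ is a constituent of $\zeta(\fm)$ and $Z(\fm)^-\cong Z(\fm^-)$ for non-empty $\fm$. The representation $Z(\fm)$ occurs in $\zeta(\fm)$ once, and $\AP(Z(\fm))=\lambda(\fm)$.
\item Every irreducible representation of $G_n$ is isomorphic to some $Z(\fm)$.
\item $Z(\fm)\cong Z(\fm')$ if and only if for every $j$ the $j$-th rows of $\fm$ and $\fm'$ have the same support.
\end{enumerate}
\end{introthm}

A list without repetitions, in terms of Young tableaux, is given in \S\ref{subsec:Count}. For a composition $\alpha$ of $n$, let $\Wh_\alpha(\pi)$ be the space of degenerate Whittaker functionals of type $\alpha$ (see \S\ref{subsec:Not}).

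\begin{introthm}\label{thm:Models}
Let $\pi$ be an irreducible representation of $G_n$.
\begin{enumerate}
\item If $\alpha$ lists the parts of $\AP(\pi)$ in increasing or in decreasing order, then $\dim\Wh_\alpha(\pi)=1$.
\item Among the non-zero closed $P_n$-invariant subspaces of $\pi$ there is a smallest one.
\end{enumerate}
\end{introthm}

These theorems are proved in \S\ref{sec:Class} and \S\ref{sec:Der}. They have the following global consequences, proved in \S\ref{sec:Glob}. Let $\kk$ be a number field with ring of adeles $\A$. Let $\cA_n$ be the space of all automorphic forms on $GL(n,\kk)\backslash GL(n,\A)$ in the sense of \cite{BJ}. No square-integrability is imposed.

\begin{introthm}\label{thm:MultOne}
Let $\pi,\pi'\subset\cA_n$ be irreducible subrepresentations such that $\pi_v\cong\pi'_v$ for almost all places $v$. Then $\pi=\pi'$. In particular, $\dim\Hom(\pi,\cA_n)\le1$ for every irreducible admissible representation $\pi$ of $GL(n,\A)$.
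\end{introthm}

Call a representation \emph{essentially discrete} if it is a twist, by a power of $\nu$, of an irreducible representation in the discrete spectrum of some $GL(m,\A)$.

\begin{introthm}\label{thm:Socle}
Let $\Pi_1,\dots,\Pi_t$ be essentially discrete representations whose degrees add up to $n$. Assume that $\Pi_{1,v}\times\cdots\times\Pi_{t,v}$ is irreducible for almost all $v$. Then exactly one irreducible subrepresentation of $\cA_n$ is isomorphic to a constituent of $\Pi_1\times\cdots\times\Pi_t$. This gives a bijection between such multisets $\{\Pi_1,\dots,\Pi_t\}$ and the irreducible subrepresentations of $\cA_n$.
\end{introthm}

The local components of this subrepresentation are determined in \S\ref{subsec:Socle}. In general they are not those of the isobaric sum.

\subsection{Related results}

For generic $\pi$, Theorem \ref{thm:Models}(1) is Shalika's theorem \cite{Sha}. For unitary $\pi$, Theorems \ref{thm:Irr} and \ref{thm:Models}(1) are in \cite{AGSa}, and the Hilbert space counterpart of Theorem \ref{thm:Models}(2) is Kirillov's conjecture, proved in \cite{Bar}. The existence of degenerate Whittaker functionals for all $\pi$ is due to \cite{GS}; see also \cite{GGS}. More recently, Wu and Zhang \cite{WZ} proved that all the derivatives $B^j(\pi)$ are admissible and obtained a Leibniz rule for the highest derivative, and Chan, Wu, Yu and Zhang \cite{CWYZ} constructed the Bernstein--Zelevinsky filtration in general. We do not use these two papers.

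Young tableaux entered the subject through Joseph's classification of primitive ideals \cite{Jos}; see \cite{Tra} for real groups. What Theorem \ref{thm:Class} adds to such parametrizations is the realization inside $\zeta(\fm)$ and the compatibility with derivatives. Its form was suggested by the classification of finite-dimensional modules over finite $W$-algebras by Brundan and Kleshchev \cite{BrK}. A comparable $p$-adic construction is in \cite{GL}. It is observed in \cite[\S1.1]{AGSa} that not every irreducible representation is \emph{the} largest constituent of some $\zeta(\fm)$. This agrees with Theorem \ref{thm:Class}: $\zeta(\fm)$ may have several constituents of maximal size, and we choose among them by an exponent.

In the cuspidal spectrum Theorem \ref{thm:MultOne} is due to Shalika, Piatetski-Shapiro and Jacquet--Shalika \cite{Sha,PS,JS}, and in the discrete spectrum to M\oe glin--Waldspurger \cite{MW89}. Degenerate Fourier coefficients of the discrete spectrum were studied in \cite{JL}.

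\subsection{Structure of our proof}

\subsubsection{The classification}
We use the multiplicities of generic representations in Casselman--Jacquet modules. They are non-negative and additive, and on the representations $\zeta(\fm)$ they form a unitriangular matrix. This singles out a constituent $Z(\fm)$. The triangularity is modelled on \cite{Zel} and on the straightening law \cite{DKR}. A count against the Langlands classification shows that every irreducible representation is obtained.

\subsubsection{The highest derivative}
Joseph's theorem shows that the relevant Jacquet module of $Z(\fm)$ has only one generic constituent, which gives Theorem \ref{thm:Models}(1). A dimension estimate then shows that $Z(\fm^-)$ is the only irreducible quotient of $Z(\fm)^-$. It occurs once, and $Z(\fm)^-$ is self-dual in a suitable sense. As in \cite{Zel}, these facts force irreducibility.

\subsubsection{Automorphic forms}
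We apply the Fourier expansion of \cite{Sha,PS} to forms that need not be cuspidal. For an irreducible subrepresentation of $\cA_n$, the length of the expansion equals the depth at every place. The last term embeds the product of the local highest derivatives in $\cA_{n-d}$. By Theorem \ref{thm:Irr} this product is irreducible, so we can use induction.

\subsection{Tools developed in this paper}
We show that $\Phi$ carries non-degenerate invariant pairings of smooth representations of $P_n$ to non-degenerate ones (Lemma \ref{lem:Lift}). The operator used in the proof comes from the imprimitivity theorem of \cite{dCl}; compare \cite{CWYZ}. We also show that the highest derivative of an irreducible representation has no small quotients (Lemma \ref{lem:Pure}).

\subsection{Structure of the paper}
In \S\ref{sec:Prel} we collect known results. In \S\ref{sec:Class} we prove the key lemma and classify the irreducible representations. In \S\ref{sec:Der} we prove Theorems \ref{thm:Irr}, \ref{thm:Class} and \ref{thm:Models}, and in \S\ref{sec:Glob} Theorems \ref{thm:MultOne} and \ref{thm:Socle}. Several lemmas are stated where they are needed and proved in \S\ref{sec:Tech}, which does not depend on the results of \S\S\ref{sec:Class}--\ref{sec:Glob}. Appendix \ref{app:Ex} contains examples.

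\section{Preliminaries}\label{sec:Prel}

\subsection{Notation and conventions}\label{subsec:Not}

\begin{itemize}
\item Lie algebras are complexified and written in Gothic letters, except that $\fm$ is always a multisegment. We write $\cU$ for enveloping algebras and $\Dim$ for Gelfand--Kirillov dimension. Put $e=[F:\R]$, so that $\fg_n$ is a sum of $e$ copies of $\mathfrak{gl}_n(\C)$.
\item $G_m$ sits in the upper left corner of $G_n$, $K_n$ is the standard maximal compact subgroup, and $N_n$ is the group of upper unitriangular matrices.
\item For a composition $\alpha=(\alpha_1,\dots,\alpha_r)$ of $n$, $P_\alpha=L_\alpha U_\alpha$ is the standard parabolic subgroup and $\delta_\alpha$ is its modulus character. Normalized induction is written $\times$. We denote by $\bar\alpha$ the reversed composition, and by $\alpha^+$ the partition with the same parts.
\item Partitions are ordered by dominance. $\cO_\lambda\subset\mathfrak{gl}_n(\C)$ is the nilpotent orbit of Jordan type $\lambda$. Its dimension is $n^2-\sum_i(\lambda^t_i)^2$.
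\item Fix a non-trivial unitary character $\theta$ of $F$. Put $\psi_\alpha(u)=\theta(\sum u_{i,i+1})$ for $u\in N_n$, where the sum is over those $i$ for which $i$ and $i+1$ lie in the same block of $\alpha$. Then $\Wh_\alpha(\pi)$ is the space of continuous $(N_n,\psi_\alpha)$-equivariant functionals on $\pi$.
\item $\psi$ denotes $\psi_{(n)}$ and its restrictions. Put $Y^j=V_nV_{n-1}\cdots V_{n-j+2}$. Thus $E^j(\rho)$ is the space of Hausdorff $(Y^j,\psi)$-coinvariants of $\rho$, twisted by $\nu^{-(j-1)/2}$.
\item $z_\alpha$ is the real diagonal matrix equal to $r+1-i$ on the $i$-th block, viewed in the Lie algebra of $L_\alpha$. Its eigenvalues on $\fu_\alpha$ are positive integers. The \emph{height} $h(\sigma)$ of an irreducible representation $\sigma$ of $L_\alpha$ is the real part of the scalar $\sigma(z_\alpha)$.
\end{itemize}

\subsection{Smooth representations}\label{subsec:Smooth}

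Let $\Rep(P_n)$ be the category of smooth Fr\'echet representations of $P_n$ of moderate growth. For a product $G$ of general linear groups, let $\cM(G)$ be the category of Casselman--Wallach representations. The functor $\pi\mapsto\pi_K$ of $K$-finite vectors is an equivalence between $\cM(G)$ and the category of Harish-Chandra modules \cite[Ch.~11]{Wal}, and we use it freely.

Let $\pi\in\cM(G_n)$ be irreducible. Its annihilator in each copy of $\cU(\mathfrak{gl}_n(\C))$ is a primitive ideal with associated variety $\overline{\cO}_{\AP(\pi)}$. Moreover,
$$2\Dim\pi_K=\Dim\bigl(\cU(\fg_n)/\Ann\pi\bigr)=e\dim\cO_{\AP(\pi)} .$$
Annihilator varieties are compatible with parabolic induction. In particular, $\AP(\pi)\le\lambda(\fm)$ for every constituent $\pi$ of $\zeta(\fm)$. See \cite{Vog} and \cite[\S\S2.3--2.4]{AGSa}. Two-sided ideals of $\cU(\fg_n)$ are $\Ad(G_n)$-stable, because $GL(n,\C)$ is connected.

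\begin{thm}[\cite{Sha,Kos,Vog,CHM}]\label{thm:Gen}
The functor of non-degenerate Whittaker functionals is exact on $\cM(G)$. Its value has dimension one on a principal series, and at most one on an irreducible representation. An irreducible representation is generic if and only if its annihilator variety is the whole nilpotent cone, and if and only if its annihilator is generated by a maximal ideal of the center of $\cU(\fg)$.
\end{thm}

Thus a principal series has exactly one generic constituent. If $\sigma$ is irreducible and not generic, then no generic constituent appears when $\sigma$ is parabolically induced or is tensored with a finite-dimensional representation.

\begin{thm}[{\cite[Theorem A]{AGSa}, \cite[Theorem A]{AGSb}}]\label{thm:AGS}
Let $\pi\in\cM(G_n)$ be irreducible of depth $d$. Then $E^d(\pi)$, as a representation of $G_{n-d}$, belongs to $\cM(G_{n-d})$, and $\fv_{n-d+1}$ acts on it nilpotently. In particular, $E^j(\pi)=0$ for $j>d$.
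\end{thm}

\subsection{Jacquet modules}\label{subsec:Jac}

Let $\pi\in\cM(G_n)$. The module $\pi_K$ is finitely generated over $\cU(\fn_n)$, and the spaces $H_i(\fu_\alpha,\pi_K)$ are Harish-Chandra modules for $L_\alpha$ \cite[\S2]{HS}. Put
$$J_\alpha(\pi):=\delta_\alpha^{-1/2}\otimes\pi_K/\fu_\alpha\pi_K,\qquad r_\alpha(\pi):=\sum_i(-1)^i\,[\delta_\alpha^{-1/2}\otimes H_i(\fu_\alpha,\pi_K)] .$$
By Frobenius reciprocity and the Casselman--Wallach theorem, $\pi/\overline{\fu_\alpha\pi}$ is the globalization of $\pi_K/\fu_\alpha\pi_K$. Hence
\begin{equation}\label{eq:Wh}
\dim\Wh_\alpha(\pi)=\text{the number of generic constituents of }J_\alpha(\pi).
\end{equation}

\begin{defn}
For an irreducible representation $\sigma$ of $L_\alpha$, put
$$c_\sigma(\pi):=\sum_{k\ge0}\bigl[\delta_\alpha^{-1/2}\otimes\fu_\alpha^k\pi_K/\fu_\alpha^{k+1}\pi_K:\sigma\bigr].$$
\end{defn}

The $k$-th module here is a quotient of $\fu_\alpha^{\otimes k}\otimes J_\alpha(\pi)$. Its heights tend to infinity with $k$, so $c_\sigma(\pi)$ is a non-negative integer. The same definition applies to products of general linear groups. The next lemma is essentially contained in \cite{HS}; the details are in \S\ref{subsec:PfJac}.

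\begin{lem}\label{lem:Jac}$ $
\begin{enumerate}[(i)]
\item $c_\sigma(\pi)$ is the coefficient of $\sigma$ in $r_\alpha(\pi)\otimes\Sym(\fu_\alpha)$. In particular, $c_\sigma$ is additive in exact sequences. This also holds for products of general linear groups.
\item For $\pi_i\in\cM(G_{n_i})$ we have
$$r_\alpha(\pi_1\times\cdots\times\pi_d)=\sum_{\beta^1+\cdots+\beta^d=\alpha}r_{\beta^1}(\pi_1)\times\cdots\times r_{\beta^d}(\pi_d).$$
Here $\beta^i\in\Z_{\ge0}^r$ has sum $n_i$, and the product on the right is taken block by block.
\end{enumerate}
\end{lem}

\begin{cor}\label{cor:Supp}
Every irreducible $\pi$ is a constituent of a principal series $\chi_1\times\cdots\times\chi_n$, and the support of $\{\chi_1,\dots,\chi_n\}$ depends only on $\pi$. We denote it by $\supp\pi$.
\end{cor}

\begin{proof}
By Casselman's subrepresentation theorem, $\pi$ embeds in a principal series and some character $\chi'$ occurs in $J_{(1,\dots,1)}(\pi)$. The $a$'s, and for $F=\C$ the $b$'s, form the infinitesimal character of $\pi$. Let $F=\R$. Since $c_{\chi'}(\chi_1\times\cdots\times\chi_n)>0$, the lemma shows that $\chi'$ is a permutation of $(\chi_i)$ multiplied by an algebraic character. The characters $x^p$ have $b=0$, so the $b$'s of the $\chi_i$ are those of $\chi'$.
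\end{proof}

\section{Classification of irreducible representations}\label{sec:Class}

\subsection{The key lemma}

Let $\fm=\{\Delta_1,\dots,\Delta_d\}$ and $\lambda=\lambda(\fm)=(\lambda_1,\dots,\lambda_r)$, so that $\lambda_1=d$. Let $\sigma_j$ be the generic constituent of the product of the characters in the $j$-th row. Put
$$T(\fm):=\sigma_r\boxtimes\cdots\boxtimes\sigma_1 .$$
This is a generic irreducible representation of $L_{\bar\lambda}$.

\begin{lem}[The key lemma]\label{lem:Key}
We have $c_{T(\fm)}(\zeta(\fm))=1$. Let $\sigma$ be a generic irreducible representation of $L_\alpha$ with $c_\sigma(\zeta(\fm))>0$. Then $\alpha^+\le\lambda$. If moreover $\alpha=\bar\lambda$, then either $\sigma\cong T(\fm)$ or $h(\sigma)>h(T(\fm))$.
\end{lem}

\begin{proof}
Let $l_i$ be the length of $\Delta_i$. By Lemma \ref{lem:Jac}, $c_\sigma(\zeta(\fm))$ is the coefficient of $\sigma$ in
$$\sum_{\beta^1+\cdots+\beta^d=\alpha}\bigl(r_{\beta^1}\la\Delta_1\ra\times\cdots\times r_{\beta^d}\la\Delta_d\ra\bigr)\otimes\Sym(\fu_\alpha).$$
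Each $r_{\beta^i}\la\Delta_i\ra$ is a virtual finite-dimensional representation. If some $\beta^i$ has an entry greater than $1$, the corresponding term has no generic constituents. In the other terms each $\Delta_i$ contributes one unit to each of $l_i$ different blocks. Then any $j$ blocks have total size at most
$$\sum_i\min(j,l_i)=\lambda_1+\cdots+\lambda_j .$$
This proves that $\alpha^+\le\lambda$.

Let $\alpha=\bar\lambda$. For every $j$ the bound is attained by the last $j$ blocks. Hence $\Delta_i$ contributes to exactly the last $l_i$ blocks, and only one term remains. On the last $l$ blocks $z_\alpha$ takes the values $l,\dots,1$. For $\Delta=(\chi_1,\dots,\chi_l)$ the Koszul complex gives
$$r_{(1,\dots,1)}\la\Delta\ra=\delta_{(1,\dots,1)}^{-1/2}\otimes\la\Delta\ra\otimes\sum_q(-1)^q\Lambda^q\fn_l$$
as virtual representations of the diagonal torus. The lowest weight of $\la\Delta\ra$, with $q=0$, contributes $\chi_l\boxtimes\cdots\boxtimes\chi_1$. All the other characters have larger height. Tensoring with $\Sym^k(\fu_\alpha)$ for $k>0$ also raises the height. So the part of lowest height in our term is the exterior product of the principal series attached to the rows. Its only generic constituent is $T(\fm)$, and it occurs once.
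\end{proof}

Since $c_{T(\fm)}$ is additive and takes non-negative integer values, we can make the following definition. We check in \S\ref{subsec:PfIrr} that it agrees with Theorem \ref{thm:Class}(1).

\begin{defn}\label{def:Z}
$Z(\fm)$ is the unique irreducible constituent of $\zeta(\fm)$ on which $c_{T(\fm)}$ does not vanish. It occurs once, and $c_{T(\fm)}(Z(\fm))=1$.
\end{defn}

\begin{cor}\label{cor:Inj}
If $Z(\fm)\cong Z(\fm')$ then $\lambda(\fm)=\lambda(\fm')$ and $T(\fm)\cong T(\fm')$.
\end{cor}

\begin{proof}
Both $c_{T(\fm)}(\zeta(\fm'))$ and $c_{T(\fm')}(\zeta(\fm))$ are positive. Apply the key lemma to each of them.
\end{proof}

\subsection{Standard multisegments}\label{subsec:Count}

Characters of $F^\times$ correspond to pairs $(a,b)$ with $a\equiv b$ modulo $\Z$. A sequence of such pairs is a segment exactly when $a_j-a_{j+1}\in\Z_{>0}$ and
$$b_j-b_{j+1}\in\Z_{>0}\quad(F=\C),\qquad b_j-b_{j+1}=1\in\C/2\Z\quad(F=\R).$$
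A \emph{decreasing tableau} in a coset $\kappa\in\C/\Z$ is a Young tableau with entries in $\kappa$, whose real parts decrease weakly along rows and strictly down columns. For $F=\R$, fix for each $\kappa$ one of its two lifts $\kappa^+\in\C/2\Z$.

\begin{defn}
A multisegment is \emph{standard} if it is the union, over finitely many distinct cosets $\kappa$, of multisegments of the following form.
\begin{itemize}
\item $F=\C$. Take two decreasing tableaux in $\kappa$ of the same shape. Their $i$-th columns give the $a$'s and the $b$'s of the $i$-th segment.
\item $F=\R$. Take a decreasing tableau in $\kappa$ of some shape $\mu$, and integers $0\le p_j\le\mu_j-\mu_{j+1}$. The columns give the $a$'s of the segments. Among the columns of length $j$, the first $p_j$ get $b_1=\kappa^+$ and the others get $b_1=\kappa^++1$.
\end{itemize}
\end{defn}

The supports of the rows determine these data. For the tableaux this is clear. For $F=\R$, the number of characters in the $j$-th row with $b=\kappa^++j-1$ is $p_j+p_{j+1}+\cdots$.

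\begin{prop}\label{prop:Class}
The map $\fm\mapsto Z(\fm)$ is a bijection from standard multisegments to isomorphism classes of irreducible representations. For arbitrary $\fm,\fm'$ the following are equivalent:
\begin{enumerate}[(i)]
\item $Z(\fm)\cong Z(\fm')$;
\item $\lambda(\fm)=\lambda(\fm')$ and $T(\fm)\cong T(\fm')$;
\item corresponding rows of $\fm$ and $\fm'$ have the same support.
\end{enumerate}
\end{prop}

\begin{proof}
Corollaries \ref{cor:Inj} and \ref{cor:Supp} give (i)$\Rightarrow$(ii)$\Rightarrow$(iii). Hence $Z$ is injective on standard multisegments. For surjectivity it suffices to show that both sets have the same finite number of elements with any given infinitesimal character. We record infinitesimal characters by monomials in variables $t_a$, and for $F=\C$ also $u_b$.

By the Langlands classification \cite{Kna}, the irreducible representations for $F=\C$ correspond to multisets of characters. For $F=\R$ they correspond to multisets of characters (two for each $a$) and relative discrete series of $G_2$ (one for each unordered pair $a\neq a'$ with $a-a'\in\Z$). The generating function is therefore a product over the cosets $\kappa$, whose factors are the left hand sides of
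\begin{align*}
\prod_{a,b\in\kappa}\frac1{1-t_au_b}&=\sum_\mu s_\mu(t)s_\mu(u)&&(F=\C),\\
\prod_{a\in\kappa}\frac1{(1-t_a)^2}\prod_{\substack{a,a'\in\kappa\\ a-a'>0}}\frac1{1-t_at_{a'}}&=\sum_\mu s_\mu(t)\prod_j(\mu_j-\mu_{j+1}+1)&&(F=\R).
\end{align*}
Here $s_\mu$ are the Schur functions. The first equality is Cauchy's identity. In the second, the left hand side equals $\sum_k s_{(k)}\cdot\sum_\eta s_\eta$ by Schur's identity, and Pieri's rule gives the right hand side \cite[I.4--I.5]{Mac}. The right hand sides count standard multisegments. This proves the bijection.

Assume (ii). Write $Z(\fm)\cong Z(\fm_0)$ and $Z(\fm')\cong Z(\fm'_0)$ with $\fm_0,\fm_0'$ standard. By Corollary \ref{cor:Inj}, the pair $\fm_0,\fm'_0$ satisfies (ii) and hence (iii). So $\fm_0=\fm'_0$, and (i) holds.

Finally, let $\sigma\cong Z(\fm_0)$ be generic, with $\fm_0$ standard. The key lemma with $\alpha=(n)$ shows that $\fm_0$ has one row. This row has support $\supp\sigma$. So a generic irreducible representation is determined by its support, and (iii) implies (ii).
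\end{proof}

\section{The highest derivative (Proof of Theorems \ref{thm:Irr}, \ref{thm:Class} and \ref{thm:Models})}\label{sec:Der}

\subsection{Ingredients of the proof}

In the first three lemmas $\pi\in\cM(G_n)$ is irreducible of depth $d$. For a partition $\lambda$, put $\lambda^-=(\lambda_2,\lambda_3,\dots)$.

\begin{lem}\label{lem:Joseph}
Let $\sigma$ be a generic constituent of $J_\alpha(\pi)$. Then $\alpha^+\le\AP(\pi)$. If equality holds, then the infinitesimal character of $\sigma$ depends only on $\pi$ and $\alpha$.
\end{lem}

\begin{lem}\label{lem:Pure}
If $\tau$ is an irreducible quotient of $\pi^-$, then $\dim\cO_{\AP(\tau)}\ge\dim\cO_{\AP(\pi)^-}$.
\end{lem}

Let $\iota(g)={}^tg^{-1}$. For $\tau\in\cM(G_m)$ put $\tau^\iota=\tau\circ\iota$, and let $\tau^\dagger$ be the contragredient of $\tau^\iota$. The functor $\dagger$ is a contravariant equivalence. It fixes every irreducible representation up to isomorphism, because a matrix is conjugate to its transpose and so $\tau$ and $\tau^\dagger$ have the same character.

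\begin{lem}\label{lem:Dual}
$E^d(\pi)^\dagger\cong E^d(\pi)$ as representations of $G_{n-d}$.
\end{lem}

The other two lemmas concern representations of $P_n$. Write $[v]$ for the class of $v\in\rho$ in $\Phi(\rho)$, and $\overline\Phi$ for the functor defined by $\bar\psi$. A \emph{pairing} is a continuous invariant bilinear form. We call $\rho\in\Rep(P_n)$ \emph{paired} if there is a pairing $\rho\times\rho'\to\C$ with zero left kernel, for some $\rho'\in\Rep(P_n)$. Every closed $P_n$-invariant subspace of a Casselman--Wallach representation is paired.

\begin{lem}\label{lem:Lift}
Let $n\ge2$. On every $\rho\in\Rep(P_n)$ there is a linear operator $v\mapsto v^\sharp$, commuting with morphisms, with the following properties.
\begin{enumerate}[(i)]
\item $[v^\sharp]=[v]$. For $p\in P_n$, the class $[pv^\sharp]$ is a multiple of a $P_{n-1}$-translate of $[v]$. Every continuous $V_n$-invariant functional vanishes on $v^\sharp$.
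\item A pairing $\rho\times\rho'\to\C$ induces a pairing $\Phi(\rho)\times\overline\Phi(\rho')\to\C$. If the first has zero left (or right) kernel, then so does the second.
\item If $\rho$ is paired, then $v^\sharp$ depends only on $[v]$, and $\Phi$ takes injective morphisms $X\to\rho$ to injective morphisms.
\item If $\rho$ is paired, then there is $N$ such that $\fv_n^N$ kills every vector annihilated by all the continuous $(V_n,\xi)$-equivariant functionals, for all unitary characters $\xi\ne1$.
\end{enumerate}
\end{lem}

We call $v^\sharp$ a \emph{lift} of $[v]$.

\begin{lem}\label{lem:Kill}
Let $\rho\in\Rep(P_n)$ be paired, $1\le j\le n$, and $E^j(\rho)=0$. Then $\rho$ is annihilated by an element $u\in\cU(\fp_n)$ such that $u-1$ lies in the right ideal generated by the elements $y-d\psi(y)$, $y\in\fy^j$.
\end{lem}

The proofs of these five lemmas occupy \S\S\ref{subsec:PfJoseph}--\ref{subsec:PfDual}.

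\subsection{Uniqueness of degenerate Whittaker models}

\begin{prop}\label{prop:Wh}
Let $\pi=Z(\fm)$ and $\lambda=\lambda(\fm)$. Then $\AP(\pi)=\lambda$. The only generic constituent of $J_{\bar\lambda}(\pi)$ is $T(\fm)$, and it occurs once.
\end{prop}

\begin{proof}
Put $T=T(\fm)$. Since $c_T(\pi)=1$, $T$ is a constituent of $\fu_{\bar\lambda}^{\otimes k}\otimes\sigma$ for some $k\geq0$ and some constituent $\sigma$ of $J_{\bar\lambda}(\pi)$. Such a $\sigma$ is generic. If $k>0$ then $h(\sigma)<h(T)$, contrary to the key lemma. So $T$ occurs in $J_{\bar\lambda}(\pi)$, and exactly once.

By Lemma \ref{lem:Joseph} we have $\lambda\le\AP(\pi)$, and the reverse inequality was noted in \S\ref{subsec:Smooth}. By the same lemma, every generic constituent of $J_{\bar\lambda}(\pi)$ has the infinitesimal character of $T$. It therefore has the height of $T$, and by the key lemma it is $T$.
\end{proof}

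\begin{proof}[Proof of Theorem \ref{thm:Models}(1)]
For the increasing order use \eqref{eq:Wh} and Propositions \ref{prop:Class} and \ref{prop:Wh}. For the decreasing order apply this to $\pi^\iota$, which has the same partition. Indeed, the composition of $\iota$ with conjugation by a suitable antidiagonal matrix preserves $N_n$ and interchanges $\psi_\lambda$ and $\psi_{\bar\lambda}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:Irr} and \ref{thm:Class}}\label{subsec:PfIrr}

Let $\pi=Z(\fm)$, $\lambda=\lambda(\fm)$, $d=\lambda_1$ and $T=T(\fm)=T(\fm^-)\boxtimes\sigma_1$. We show that $\pi^-\cong Z(\fm^-)$. For $d=n$ this is Theorem \ref{thm:Gen}, so let $d<n$. Write $\bar\lambda=(\alpha,d)$. For every composition $\beta$ of $n-d$ we have
\begin{equation}\label{eq:Stage}
\Wh_\beta(\pi^-)=\Wh_{(\beta,d)}(\pi).
\end{equation}
In particular, $\dim\Wh_\alpha(\pi^-)=1$ and $\pi^-\ne0$.

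\emph{Step 1. The cosocle of $\pi^-$ is irreducible.}
Let $\tau$ be an irreducible quotient of $\pi^-$, and let $\mu=\AP(\tau)$. Then $\Wh_{\bar\mu}(\tau)\ne0$. By \eqref{eq:Stage}, \eqref{eq:Wh} and Lemma \ref{lem:Joseph}, $(\bar\mu,d)^+\le\lambda$. As $d=\lambda_1$, this means that $\mu\le\lambda^-$. Lemma \ref{lem:Pure} now gives $\mu=\lambda^-$. So $\Wh_\alpha$ is non-zero on every irreducible quotient of $\pi^-$. Since $\dim\Wh_\alpha(\pi^-)=1$, the cosocle is a single irreducible representation $\tau$.

\emph{Step 2. $\tau\cong Z(\fm^-)$, and it occurs in $\pi^-$ once.}
Write $\tau=Z(\fm')$ and $T'=T(\fm')$. The center of $L_\alpha$ acts on the line $\Wh_\alpha(\tau)=\Wh_{\bar\lambda}(\pi)$. Computing this action by Proposition \ref{prop:Wh}, for $\tau$ and for $\pi$, we see that $T'$ and $T(\fm^-)$ have the same central character.

For $X\in\cM(G_{n-d}\times G_d)$, let $W(X)$ be the space of $K_{n-d}$-finite continuous functionals on $X$ that are Whittaker functionals for $G_d$. The contravariant functor $W$ is left exact. On an irreducible representation $\tau'\boxtimes\sigma$ its value is the contragredient of $\tau'_K$ if $\sigma$ is generic, and zero otherwise. On the globalization of $J:=J_{(n-d,d)}(\pi)$ its value is the contragredient of $(\pi^-)_K$. Therefore
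$$1\le[\pi^-:\tau]\le\sum_\sigma\,[J:\tau\boxtimes\sigma],$$
where $\sigma$ runs over the generic irreducible representations such that $\tau\boxtimes\sigma$ occurs in $J$.

Fix such a $\sigma$. For every $k$, the projection $\pi_K\to J$ maps $\pi_K/\fu_{\bar\lambda}^k\pi_K$ onto $J/\fu_\alpha^kJ$. Together with additivity, this gives
$$[J:\tau\boxtimes\sigma]\le c_{T'\boxtimes\sigma}(J)\le c_{T'\boxtimes\sigma}(\pi).$$
The center of $G_n$ acts on $T'\boxtimes\sigma$ and on $T$ by the central character of $\pi$. So these two representations have the same central character, and hence the same height. By the key lemma, $T'\boxtimes\sigma\cong T$. Thus $\sigma\cong\sigma_1$, $T'\cong T(\fm^-)$ and $[\pi^-:\tau]\le c_T(\pi)=1$. By Proposition \ref{prop:Class}, $\tau\cong Z(\fm^-)$.

\emph{Step 3. $\pi^-=\tau$.}
Decompose $E^d(\pi)=\bigoplus_sE_s$ into generalized eigenspaces of the identity matrix, viewed in the real Lie algebra of $G_{n-d}$. The sum is finite by Theorem \ref{thm:AGS}, and $\fv_{n-d+1}E_s\subset E_{s+1}$. Choose $s$ with $E_s\neq0$ and with minimal real part. Then $E_s$ maps isomorphically onto a direct summand of $\nu^{1/2}\otimes\pi^-$. By Step 1 this summand is everything. By Lemma \ref{lem:Dual} we have $E_s^\dagger\cong E_s$, so the socle of $\pi^-$ is isomorphic to its cosocle $\tau$. Since $\tau$ occurs only once, $\pi^-=\tau$.

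By Proposition \ref{prop:Class} this proves Theorem \ref{thm:Irr}. It also gives the following.

\begin{cor}\label{cor:Det}
An irreducible representation $\pi$ is determined by $\pi^-$ and $\supp\pi$.
\end{cor}

\begin{proof}
Let $\pi=Z(\fm)$. The representation $\pi^-=Z(\fm^-)$ determines the supports of all the rows of $\fm$ except the first. The supports of all the rows add up to $\supp\pi$. Apply Proposition \ref{prop:Class}.
\end{proof}

All the constituents of $\zeta(\fm)$ have the same support, so the corollary gives the uniqueness in Theorem \ref{thm:Class}(1) by induction. The remaining assertions of Theorem \ref{thm:Class} are in Definition \ref{def:Z} and Propositions \ref{prop:Class} and \ref{prop:Wh}. \qed

\subsection{Restriction to the mirabolic subgroup (Proof of Theorem \ref{thm:Models}(2))}

Let $d$ be the depth of $\pi$, and let $X\subset\pi$ be a non-zero closed $P_n$-invariant subspace.

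We claim that $E^d(X)\ne0$. Suppose otherwise, and let $X'$ be the closure of $\cU(\fg_n)X$. The algebra $\cU(\fg_n)$ has an exhaustive filtration $0=\mathcal F_0\subset\mathcal F_1\subset\cdots$ with $[\fy^d,\mathcal F_i]\subset\mathcal F_{i-1}$. Let $\ell$ be a continuous $(Y^d,\psi)$-equivariant functional on $X'$. If $\ell$ vanishes on $\mathcal F_{i-1}X$ and $u\in\mathcal F_i$, then $\ell\circ u$ is equivariant on $X$, and so vanishes on $X$. By induction $\ell=0$. Thus $E^d(X')=0$.

Let $u$ be the element given by Lemma \ref{lem:Kill} for $X'$. The two-sided ideal $I\subset\cU(\fg_n)$ that it generates kills $X'$. Let $I^t$ be its image under the principal anti-automorphism. Then $I^t(\pi^\vee)_K$ is a $(\fg_n,K_n)$-submodule orthogonal to $X'$, so it is zero. Hence $u$ kills $\pi$. By the form of $u$ we get $E^d(\pi)=0$, which contradicts $\pi^-\neq0$. The claim follows.

By Lemma \ref{lem:Lift}(ii) there is a non-degenerate $P_{n-d+1}$-invariant pairing between $E^d(\pi)$ and $\overline\Phi^{d-1}(\pi^\vee)$. So the space $S$ of $V_{n-d+1}$-invariants in $E^d(\pi)$ is, up to a twist, contragredient to $(\pi^\vee)^-$. It is irreducible by Theorem \ref{thm:Irr}. Fix a non-zero vector in $S_K$ and lift it $d-1$ times. This gives a non-zero vector $w\in\pi$ that does not depend on $X$.

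By Lemma \ref{lem:Lift}(iii), $E^d(X)$ injects into $E^d(\pi)$. Hence $\fv_{n-d+1}$ acts on it nilpotently and has non-zero invariants. The image of the $K_{n-d}$-finite invariants is all of $S_K$. Lifts commute with morphisms, so $w\in X$. Thus the intersection of all the subspaces $X$ is non-zero. \qed

\section{Automorphic forms (Proof of Theorems \ref{thm:MultOne} and \ref{thm:Socle})}\label{sec:Glob}

In this section $G_n$ and its subgroups are algebraic groups over $\kk$, and $\theta$ is a non-trivial character of $\A/\kk$. We put $\cA_0=\C$.

\subsection{Local and global depth}

An irreducible subrepresentation of $\cA_n$ is admissible, has a central character, and is a restricted tensor product of local representations $\pi_v$ \cite{BJ}. At archimedean places we take $\pi_v$ to be the Casselman--Wallach globalization, and we write $\pi^\infty=\bigotimes'\pi_v$. The forms of a fixed level in $\pi$ lie in a smooth Fr\'echet representation of moderate growth. So, by the Casselman--Wallach theorem, every non-zero $\eta\in\Hom(\pi,\cA_n)$ extends to an injective $G_n(\A)$-map from $\pi^\infty$ to smooth functions of moderate growth, which is continuous in each archimedean variable.

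At a finite place we use the depth and the highest derivative of \cite{BZ}, and $\supp\pi_v$ means the supercuspidal support. By \cite[Theorems 6.1 and 8.1]{Zel}, $\pi_v=Z(\fm)$ for a unique $p$-adic multisegment $\fm$, and $\pi_v^-=Z(\fm^-)$. Hence Theorem \ref{thm:Irr} and Corollary \ref{cor:Det} hold at every place. Lifts with the properties in Lemma \ref{lem:Lift}(i) also exist at finite places: take functions of small support in the subrepresentation $\Phi^+\Phi^-(\rho)\subset\rho$ of \cite[\S3.2]{BZ}.

For a smooth function $\varphi$ on $G_n(\kk)\backslash G_n(\A)$ and $1\le j\le n$, put
$$\mathsf E^j\varphi(g)=\int_{Y^j(\kk)\backslash Y^j(\A)}\varphi(yg)\bar\psi(y)\,dy,\qquad
\mathsf B^j\varphi(g)=\int_{V_{n-j+1}(\kk)\backslash V_{n-j+1}(\A)}\mathsf E^j\varphi(xg)\,dx .$$
Then $\mathsf E^1\varphi=\varphi$ and $\mathsf E^n\varphi=\mathsf B^n\varphi$. For $j<n$, Fourier expansion along $V_{n-j+1}$ gives
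\begin{equation}\label{eq:Fourier}
\mathsf E^j\varphi(g)=\mathsf B^j\varphi(g)+\sum_{\gamma\in P_{n-j}(\kk)\backslash G_{n-j}(\kk)}\mathsf E^{j+1}\varphi(\gamma g).
\end{equation}

\begin{lem}\label{lem:Depth}
Let $0\ne\eta\in\Hom(\pi,\cA_n)$, and let $d$ be the largest integer such that $\mathsf E^d\circ\eta\ne0$. Then $\mathsf B^d\circ\eta\neq0$, and $\pi_v$ has depth $d$ for every $v$.
\end{lem}

\begin{proof}
By \eqref{eq:Fourier}, $\mathsf B^d\circ\eta=\mathsf E^d\circ\eta$. The functional $w\mapsto\mathsf E^d\eta(w)(1)$ is non-zero on some pure tensor. Hence $E^d(\pi_v)\ne0$, and the depth $d_v$ of $\pi_v$ is at least $d$.

Suppose that $d_v>d$. Lift a non-zero vector of $E^{d_v}(\pi_v)$ successively to vectors $w_j\in E^j(\pi_v)$ for $j=d_v-1,\dots,1$. Then $w_1\ne0$. Let $j\le d$ and $p\in P_n(\kk_v)$. By Lemma \ref{lem:Lift}(i), the class of $pw_1$ in $E^j(\pi_v)$ is a multiple of a $P_{n-j+1}(\kk_v)$-translate of $w_j$. By the same statement it is killed by all $V_{n-j+1}(\kk_v)$-invariant functionals.

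Complete $w_1$ to a non-zero pure tensor $w\in\pi^\infty$, and let $\varphi=\eta(w)$. We have shown that $\mathsf B^j\varphi$ vanishes on $P_n(\A)$ for all $j\le d$. By \eqref{eq:Fourier} and descending induction on $j$, $\varphi$ vanishes on $P_n(\A)$. Since it has a central character, it vanishes on $G_n(\kk)P_{(n-1,1)}(\A)$. This set is dense in $G_n(\A)$, because $\mathbb P^{n-1}(\kk)$ is dense in $\prod_v\mathbb P^{n-1}(\kk_v)$ by weak approximation. So $\varphi=0$, contrary to the injectivity of $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:MultOne}}

We use induction on $n$. Let $\pi\subset\cA_n$ be irreducible, and let $d$ be the common depth of the $\pi_v$. For $\eta\in\Hom(\pi,\cA_n)$ put
$$\eta^-(w)(g)=\nu(g)^{-d/2}\,\mathsf B^d\eta(w)(g),\qquad w\in\pi^\infty,\ g\in G_{n-d}(\A).$$
By Lemma \ref{lem:Depth}, $\eta^-\ne0$ whenever $\eta\ne0$. At each place $\eta^-$ factors through $\pi_v\to\pi_v^-$. Taking $\eta$ to be the inclusion, we see that the spherical vector has non-zero image in $\pi_v^-$ for almost all $v$. These images define a restricted product $\pi^-:=\bigotimes'\pi_v^-$, and every $\eta^-$ descends to an equivariant map on it.

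By Theorem \ref{thm:Irr}, $\pi^-$ is irreducible. The functions $\eta^-(w)$ are smooth, left $G_{n-d}(\kk)$-invariant and of moderate growth, so the $K$-finite vectors of $\pi^-$ go to automorphic forms. We obtain an injective linear map
$$\Hom(\pi,\cA_n)\hookrightarrow\Hom(\pi^-,\cA_{n-d}).$$
Thus $\pi^-$ embeds in $\cA_{n-d}$, and by induction $\dim\Hom(\pi,\cA_n)=1$.

By \cite{Lan}, $\pi$ is a constituent of a product of cuspidal representations. By \cite[II, Theorem 4.4]{JS}, the multiset $\cusp(\pi)$ of these representations is determined by almost all the $\pi_v$. In turn it determines $\supp\pi_v$ at every place.

Now let $\pi'\subset\cA_n$ be irreducible, with $\pi'_v\cong\pi_v$ for almost all $v$. Then $\supp\pi'_v=\supp\pi_v$ for all $v$. By induction, $\pi'^-\cong\pi^-$. Corollary \ref{cor:Det} gives $\pi'_v\cong\pi_v$ for all $v$. Since $\dim\Hom(\pi,\cA_n)=1$, we get $\pi'=\pi$. \qed

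\subsection{Proof of Theorem \ref{thm:Socle}}\label{subsec:Socle}

A \emph{global segment} is a set $\Delta=\{\varrho,\nu\varrho,\dots,\nu^{l-1}\varrho\}$, where $\varrho$ is cuspidal and not necessarily unitary. By \cite{MW89}, the essentially discrete representations are indexed by global segments: $\Sp(\Delta)$ is the one with cuspidal support $\Delta$. The \emph{center} of $\Delta$ is the real number $x$ such that $\nu^{-x}\otimes\Sp(\Delta)$ is unitary. As in \cite{Zel}, two global or $p$-adic segments are \emph{linked} if their union is a segment and neither contains the other. We call a multisegment \emph{unlinked} if no two of its segments are linked. There is exactly one unlinked multisegment with a given cuspidal support.

Let $\fm=\{\Delta_1,\dots,\Delta_t\}$ and $I(\fm)=\Sp(\Delta_1)\times\cdots\times\Sp(\Delta_t)$. Let $v$ be a finite place at which everything is unramified. Each unramified character $\chi$ in $\supp\varrho_v$ gives a local segment $\{\chi,\dots,\nu^{l-1}\chi\}$. Doing this for all the $\Delta_i$ we get a multisegment $\fm_v$. We use the following facts.
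\begin{enumerate}[(a)]
\item The center of a local segment coming from $\Delta_i$ differs from that of $\Delta_i$ by less than $1/2$ \cite[I, Corollary 2.5]{JS}. The centers of linked segments differ by at least $1$.
\item The product of the characters attached to a multiset of local segments is irreducible if and only if this multiset is unlinked \cite[Theorem 4.2]{Zel}. Such a product is spherical. So by (a), $I(\fm)_v$ is the product of the characters attached to $\fm_v$. Also, $Z(\fm_v)$ is spherical if and only if $\fm_v$ is unlinked.
\item If $\fm_v$ is unlinked, then so is $\fm$.
\end{enumerate}
Call $\fm$ \emph{good} if $\fm_v$ is unlinked for almost all $v$. By (b), this is the assumption of Theorem \ref{thm:Socle}.

The argument for the next lemma is the one that underlies Franke's filtration \cite{Fra}.

\begin{lem}\label{lem:Franke}
Every irreducible $\pi\subset\cA_n$ embeds in a product $\Sp(\Delta_1)\times\cdots\times\Sp(\Delta_t)$ in which the centers of the $\Delta_i$ decrease weakly.
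\end{lem}

\begin{proof}
Let $A_\alpha\cong\R_{>0}^r$ be the split component of the center of $L_\alpha(\A)$. The normalized constant terms of $\pi$ along $P_\alpha$ decompose into generalized eigenvectors for the left action of $A_\alpha$. Finitely many characters $\chi$ occur, and we call the pairs $(\alpha,\chi)$ exponents. Write $|\chi|=\nu^{x_1}\boxtimes\cdots\boxtimes\nu^{x_r}$. The \emph{polygon} of the exponent is the piecewise linear function on $[0,n]$ that vanishes at $0$ and has slope $x_i$ on the $i$-th block. Its \emph{nodes} lie over the partial sums of $\alpha$. By transitivity of constant terms, deleting some inner nodes and joining the others by line segments gives the polygon of another exponent.

The exponent with $\alpha=(n)$ has a concave polygon. Among the exponents with concave polygon take those whose polygon has the largest integral, and among these take one, $(\alpha,\chi)$, with the most nodes. No exponent has a polygon obtained from this one by adding a node on or above it. Indeed, a node on it would increase the number of nodes, and for a node above it the concave hull would have a larger integral.

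By Langlands' criterion \cite[I.4.11]{MW95}, this says that the $\chi$-component of the constant term is square-integrable on $L_\alpha(\kk)\backslash L_\alpha(\A)^1$. Apply to this component a linear combination of left translations by $A_\alpha$ that makes it a non-zero eigenvector. We get a non-zero morphism from $\pi$ to the representation induced from the $\chi$-twist of the discrete spectrum of $L_\alpha$. The discrete spectrum is semisimple, and we project to a suitable irreducible summand.
\end{proof}

\emph{Step 1. Every irreducible $\pi\subset\cA_n$ is a constituent of $I(\fm)$ for a good $\fm$.}
Embed $\pi$ in $I(\fm)$ as in the lemma. By (a), for almost all $v$ no segment in the product $I(\fm)_v$ precedes a later one in the sense of \cite{Zel}. By \cite[Theorem 6.1]{Zel}, the only irreducible subrepresentation of $I(\fm)_v$ is $Z(\fm_v)$. Hence $Z(\fm_v)\cong\pi_v$ is spherical for almost all $v$, and $\fm$ is good by (b).

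\emph{Step 2. If $\fm$ is good, then some constituent of $I(\fm)$ embeds in $\cA_n$.}
The representation $I(\fm)$ has finite length, so finitely many vectors $f^i$ generate it over the global Hecke algebra. Twist its $j$-th factor by $\nu^{(t-j)s}$. For $f\in I(\fm)$ let $f_s$ be the flat section through $f$, and let $\mathcal E(f,s)$ be its Eisenstein series. This series converges for large $\operatorname{Re}s$, is not identically zero if $f\ne0$, and continues meromorphically. Its leading Laurent coefficients are automorphic forms \cite[II.1, IV.1]{MW95}.

Each isotypic component of $I(\fm)$ under the maximal compact subgroup of $G_n(\A)$ has a finite basis of vectors $Xf^i$, with $X$ in the Hecke algebra. The vectors $Xf^i_s$ depend holomorphically on $s$ and remain a basis near $s=0$. So the order of $\mathcal E(f,s)$ at $s=0$ is at least the minimum $N$ of the orders of the $\mathcal E(f^i,s)$. Then $f\mapsto\lim_{s\to0}s^{-N}\mathcal E(f,s)$ is a non-zero morphism $I(\fm)\to\cA_n$. Its image has finite length, and so contains an irreducible subrepresentation $\pi(\fm)$.

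\emph{Step 3. Uniqueness.}
If $\fm$ is good, all the constituents of $I(\fm)$ agree at almost all places. So $\pi(\fm)$ is unique by Theorem \ref{thm:MultOne}. By (c), $\fm$ is the unlinked multisegment with support $\cusp(\pi(\fm))$, so $\pi(\fm)$ determines $\fm$. \qed

\medskip
To find the local components, let $\fm^-$ be obtained by removing the top element of every global segment. If $\fm$ is good then so is $\fm^-$, and $\pi(\fm)^-$ agrees with $\pi(\fm^-)$ at almost all places. Hence $\pi(\fm)^-\cong\pi(\fm^-)$ by Theorem \ref{thm:MultOne}. By Corollary \ref{cor:Det}, this determines $\pi(\fm)_v$ recursively at every place.

\section{Proofs of the technical lemmas}\label{sec:Tech}

\subsection{Casselman--Jacquet multiplicities (Proof of Lemma \ref{lem:Jac})}\label{subsec:PfJac}

Write $\fu=\fu_\alpha$, $\fn=\fn_n$ and $z=z_\alpha$.

(i) Since $\fn$ is nilpotent, the ideal $\fu\,\cU(\fn)$ has the Artin--Rees property \cite[\S4.2]{MR}. So the functor $X\mapsto\widehat X=\varprojlim X/\fu^kX$ is exact on finitely generated $\cU(\fn)$-modules. The completion of $\cU(\fn)$ is the product of its $z$-weight spaces. Hence for $X=\cU(\fn)$ the map $H_*(\fu,X)\to H_*(\fu,\widehat X)$ is an isomorphism, both sides being $\cU(\fn/\fu)$ in degree zero. Using a resolution by finitely generated free modules, we get the same for $X=\pi_K$.

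Each generalized $z$-eigenspace of $\pi_K/\fu^k\pi_K$ stabilizes as $k$ grows, and $\widehat{\pi_K}$ is the product of these stable eigenspaces. So its Koszul complex is a product of finite complexes of Harish-Chandra modules for $L_\alpha$. Their Euler characteristics give
$$\Bigl(\sum_\sigma c_\sigma(\pi)[\sigma]\Bigr)\otimes\sum_q(-1)^q\Lambda^q\fu=r_\alpha(\pi).$$
It remains to multiply by $\Sym(\fu)$, which is inverse to $\sum(-1)^q\Lambda^q\fu$. The proof for products of general linear groups is the same.

(ii) Let $\Theta_\pi$ be the character of $\pi$ on the regular semisimple set, multiplied by the square root of the absolute value of the Weyl discriminant. The formula for induced characters \cite[\S5]{HS} reads
$$\Theta_{\pi_1\times\cdots\times\pi_d}(g)=\sum\prod_i\Theta_{\pi_i}(g|_{W_i}),$$
where the sum is over the $g$-stable decompositions $F^n=\bigoplus W_i$ with $\dim W_i=n_i$. Call a regular element $g\in L_\alpha$ \emph{contracting} if all the eigenvalues of $\Ad(g)$ on $\fu$ have modulus less than $1$. The theorem of Hecht and Schmid \cite[Theorem 3.6]{HS} says that $\Theta_\pi(g)=\Theta_{r_\alpha(\pi)}(g)$ for contracting $g$.

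As $g$ is regular, a $g$-stable decomposition of $F^n$ is the same as a $g$-stable decomposition of each block. If $g$ is contracting, then so is each $g|_{W_i}\in L_{\beta^i}$. Therefore the two sides of (ii) have the same character at contracting elements. For any $g$ that is regular in $L_\alpha$, both characters are finite sums of exponentials in $s$ along the curve $g\exp(-sz)$, and this curve is contracting for large $s$. So the characters agree at $g$. Linear independence of characters completes the proof. \qed

\subsection{Generic constituents of Jacquet modules (Proof of Lemma \ref{lem:Joseph})}\label{subsec:PfJoseph}

For a word $w\in\C^n$, let $\cL(w)$ be the simple $\mathfrak{gl}_n(\C)$-module whose highest weight, plus the half-sum of the positive roots, is $w$. For $\kappa\in\C/\Z$ let $w^\kappa$ be the subword formed by the entries in $\kappa$. Let $\sP(w^\kappa)$ be its Robinson--Schensted insertion tableau, with weakly increasing rows.

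\begin{thm}[{Joseph \cite{Jos}; see \cite[\S1]{Bru} for this formulation}]\label{thm:Jos}
$\Ann\cL(w)=\Ann\cL(w')$ if and only if $\sP(w^\kappa)=\sP(w'^\kappa)$ for all $\kappa$. The associated variety of $\Ann\cL(w)$ is $\overline{\cO}_\mu$, where $\mu_j$ is the sum over $\kappa$ of the lengths of the $j$-th rows of the $\sP(w^\kappa)$.
\end{thm}

We treat each copy $\fg=\mathfrak{gl}_n(\C)$ in $\fg_n$ separately. Write $\fg=\bar\fu\oplus\fl\oplus\fu$ according to $\alpha$. Let $I$ be the annihilator of $\pi$ in $\cU(\fg)$, and let $I_0$ be its subspace of $z_\alpha$-weight zero. An element $x\in I_0$ can be written as $x_\fl+x'$, with $x_\fl\in\cU(\fl)$ and $x'\in\fu\,\cU(\fg)\bar\fu$. Then $x_\fl$ kills $\pi_K/\fu_\alpha\pi_K$, and so kills $\delta_\alpha^{1/2}\otimes\sigma$. Let $\xi$ be the infinitesimal character of the latter. By Theorem \ref{thm:Gen}, $x_\fl$ kills every $\fl$-module with infinitesimal character $\xi$.

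Let $\cL$ be a simple $\fg$-module generated by a lowest weight vector $v$, such that $\cU(\fl)v$ has infinitesimal character $\xi$. Then $I_0v=0$. Hence the submodule $Iv$ does not contain $v$, and so $I\cL=0$. Conjugation by the longest Weyl group element preserves $I$ and turns $\cL$ into a highest weight module. We conclude that $I\subset\Ann\cL(w)$ for every word $w$ obtained by listing the infinitesimal characters of the blocks of $\sigma$, from the last block to the first, in any order inside each block.

Choose the order so that inside each block the entries in each coset increase weakly. Then $w^\kappa$ is a concatenation of $r$ weakly increasing words, of lengths $\beta^\kappa_1,\dots,\beta^\kappa_r$, and $\sum_\kappa\beta^\kappa=\bar\alpha$. The Robinson--Schensted--Knuth correspondence encodes these $r$ words by $\sP(w^\kappa)$ together with a semistandard tableau $\sQ^\kappa$ of the same shape $\mu^\kappa$ and of content $\beta^\kappa$.

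Fix a chain $S_1\subset\cdots\subset S_r$, where $S_j$ indexes $j$ largest parts of $\bar\alpha$. A column of $\sQ^\kappa$ of length $l$ has at most $\min(j,l)$ entries in $S_j$. Hence
\begin{equation}\label{eq:RSK}
\sum_{i\in S_j}\beta_i^\kappa\le\mu_1^\kappa+\cdots+\mu_j^\kappa .
\end{equation}
Summing over $\kappa$ and using $I\subset\Ann\cL(w)$, we get $\alpha^+\le\sum_\kappa\mu^\kappa\le\AP(\pi)$.

Suppose that $\alpha^+=\AP(\pi)$. Then the prime ideals $I\subset\Ann\cL(w)$ have the same variety, so they are equal \cite[\S3]{BoK}. By Theorem \ref{thm:Jos}, $I$ determines the tableaux $\sP(w^\kappa)$. Moreover, \eqref{eq:RSK} is an equality for all $j$ and $\kappa$. So the entries of a column of $\sQ^\kappa$ of length $l$ are exactly the elements of $S_l$. Thus the $\sQ^\kappa$ are determined as well, and hence so is $w$. \qed

\subsection{Quotients of the highest derivative (Proof of Lemma \ref{lem:Pure})}

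We need two elementary facts. The second is a form of Kashiwara's lemma.

\begin{lem}\label{lem:GK}
If a module over a finite-dimensional Lie algebra $\mathfrak a$ is finitely generated over a subalgebra $\mathfrak b$, then it has the same Gelfand--Kirillov dimension over $\mathfrak a$ and over $\mathfrak b$.
\end{lem}

\begin{proof}
Let $W$ be a finite-dimensional subspace that generates it over $\mathfrak b$. Choose $c$ with $\mathfrak aW\subset\cU_c(\mathfrak b)W$. Since $\mathfrak a\,\cU_k(\mathfrak b)\subset\cU_k(\mathfrak b)\mathfrak a$, we get $\cU_k(\mathfrak b)W\subset\cU_k(\mathfrak a)W\subset\cU_{ck}(\mathfrak b)W$.
\end{proof}

\begin{lem}\label{lem:Kash}
Put $\chi=-d\psi$. Let $X$ be a $\fp_n$-module on which the operators $x-\chi(x)$, $x\in\fv_n$, are locally nilpotent. Then $X$ is generated by their common kernel.
\end{lem}

\begin{proof}
The $G_{n-1}$-orbit of $\psi$ is open. So there are a basis $x_i$ of $\fv_n$ and elements $q_j\in\fg_{n-1}$ with $\chi([x_i,q_j])=\delta_{ij}$. Put $\tilde x_i=x_i-\chi(x_i)$, and let $X_k$ be the common kernel of the monomials of degree $k+1$ in the $\tilde x_i$. Each $[\tilde x_i,q_j]-\delta_{ij}$ is a linear combination of the $\tilde x_l$. By induction, for $w\in X_0$ and multi-indices with $|\beta|=|\gamma|=k$, we get $q^\beta w\in X_k$ and $\tilde x^\gamma q^\beta w=\delta_{\beta\gamma}\beta!\,w$. Therefore every $v\in X_k$ satisfies
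$$v-\sum_{|\beta|=k}\frac1{\beta!}\,q^\beta\tilde x^\beta v\in X_{k-1},$$
where $\tilde x^\beta v\in X_0$. The lemma follows by induction on $k$.
\end{proof}

Now let $\lambda=\AP(\pi)$, $\mu=\AP(\tau)$ and $\fy=\fy^d$. Pull the $K_{n-d}$-finite functionals on $\tau$ back to $\pi$. They form a subspace $W$ of the continuous dual $\pi^*$. Put $X=\cU(\fg_n)W$. This is a non-zero finitely generated $\fg_n$-module.

The $(\fg_n,K_n)$-submodule $(\Ann X)^t\pi_K$ is annihilated by $X$, so it is zero. Hence $(\Ann X)^t\subset\Ann\pi$. The Bernstein inequality of Gabber and Joseph \cite[Theorem 9.11]{KL} gives
\begin{equation}\label{eq:Bern}
e\dim\cO_\lambda\le\Dim\bigl(\cU(\fg_n)/\Ann X\bigr)\le2\Dim X .
\end{equation}

Let $W'\subset X$ be the subspace on which $\fy$ acts by $\chi$. It is a module over $\fs=\fp_{n-d+1}+\fy$. It consists of $K_{n-d}$-finite continuous functionals on $E^d(\pi)$, so by Theorem \ref{thm:AGS} it is a Harish-Chandra module for $G_{n-d}$. Being finitely generated, it lies in the image of $\cU_k(\fg_n)\otimes W$ for some $k$. Thus over $\fg_{n-d}$ we have
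$$2\Dim W'\le2\Dim W=e\dim\cO_\mu .$$
By Lemma \ref{lem:GK} the same bound holds over $\fs$.

The adjoint action of $\fy$ on $\cU(\fg_n)$ is locally nilpotent, and $\fy$ acts on $W$ by $\chi$. So the operators $y-\chi(y)$ are locally nilpotent on $X$. Applying Lemma \ref{lem:Kash} $d-1$ times, we see that $X$ is a quotient of $\cU(\fp_n)\otimes_{\cU(\fs)}W'$. The codimension of $\fs$ in $\fp_n$ is $e(d-1)(2n-d)/2$. By the PBW theorem and Lemma \ref{lem:GK},
$$2\Dim X\le e(d-1)(2n-d)+e\dim\cO_\mu .$$
On the other hand, $\dim\cO_\lambda-\dim\cO_{\lambda^-}=(d-1)(2n-d)$, because $\lambda^-$ is obtained from $\lambda$ by shortening each of its $d$ columns by one. Together with \eqref{eq:Bern}, this gives $\dim\cO_{\lambda^-}\le\dim\cO_\mu$. \qed

\subsection{Lifts and pairings (Proofs of Lemmas \ref{lem:Lift} and \ref{lem:Kill})}

Write $V=V_n$. Identify its Pontryagin dual $\widehat V$ with the row vectors $\xi=(\xi_1,\dots,\xi_{n-1})$, so that $\psi=(0,\dots,0,1)$. Use dual Haar measures. The group $G_{n-1}$ acts transitively on the non-trivial characters, and the stabilizer of $\psi$ is $P_{n-1}$. On $\Omega=\{\xi_{n-1}\ne0\}$ let $s(\xi)\in G_{n-1}$ be the inverse of the matrix obtained from the identity by replacing its last row by $\xi$. Then $s(\xi)$ takes $\psi$ to $\xi$, and $s(\psi)=1$.

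\begin{proof}[Proof of Lemma \ref{lem:Lift}]
For $f\in C_c^\infty(\Omega,\rho)$, the function $\hat f(x)=\int\overline{\xi(x)}f(\xi)\,d\xi$ is a $\rho$-valued Schwartz function on $V$. By moderate growth, the integral
$$R(f)=\int_V\rho(x)\hat f(x)\,dx$$
converges and depends continuously on $f$. By Fourier inversion,
\begin{equation}\label{eq:Inv}
\ell(R(f))=\ell(f(\xi))\quad\text{for every continuous $(V,\xi)$-equivariant functional }\ell .
\end{equation}
Fix $\phi\in C_c^\infty(\Omega)$ with $\phi(\psi)=1$. Define $v^\sharp=R(f_v)$, where $f_v(\xi)=\phi(\xi)s(\xi)v$.

(i) The first and last assertions are \eqref{eq:Inv} for $\psi$ and for the trivial character. For the second it suffices to take $p=g\in G_{n-1}$. Let $\xi=g^{-1}\psi$. If $\ell$ is $(V,\psi)$-equivariant, then $\ell\circ g$ is $(V,\xi)$-equivariant. So by \eqref{eq:Inv}, $[gv^\sharp]$ is zero if $\xi\notin\Omega$, and equals $\phi(\xi)[gs(\xi)v]$ otherwise. In the second case $gs(\xi)\in P_{n-1}$.

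(ii) By continuity and moderate growth, there are an integer $N_0$ and continuous seminorms $q,q'$ with
\begin{equation}\label{eq:Growth}
|\la xv,v'\ra|\le(1+|x|)^{N_0}q(v)q'(v'),\qquad x\in V .
\end{equation}
Define a distribution $\mu_{v,v'}$ on $\widehat V$ by $\la xv,v'\ra=\int\xi(x)\,d\mu_{v,v'}(\xi)$. By \eqref{eq:Growth}, $(v,v')\mapsto\mu_{v,v'}$ is a continuous map into a fixed Sobolev space.

For $g\in G_{n-1}$ we have $g_*\mu_{v,v'}=\mu_{gv,gv'}$. So the derivative of $\mu_{v,v'}$ along the vector field of $A\in\fg_{n-1}$ is, up to sign, $\mu_{Av,v'}+\mu_{v,Av'}$. All iterated derivatives of this kind therefore lie in the same Sobolev space. These vector fields span the tangent space at every non-trivial character. Hence away from the trivial character $\mu_{v,v'}=m_{v,v'}(\xi)\,d\xi$, where $m_{v,v'}$ is a smooth function that depends continuously on $(v,v')$. It satisfies
$$m_{xv,v'}(\xi)=m_{v,x^{-1}v'}(\xi)=\xi(x)m_{v,v'}(\xi),\qquad m_{gv,gv'}(g\xi)=\nu(g)\,m_{v,v'}(\xi).$$
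Thus $\la[v],[v']\ra:=m_{v,v'}(\psi)$ is a well-defined pairing of $\Phi(\rho)$ with $\overline\Phi(\rho')$.

We have $\la R(f),v'\ra=\int m_{f(\xi),v'}(\xi)\,d\xi$. For $f\in C_c^\infty(\Omega)\otimes\rho$ this is the definition of $\mu$, and the general case follows by density. In particular,
\begin{equation}\label{eq:Pair}
\la v^\sharp,v'\ra=\int\phi(\xi)\,\nu(s(\xi))\,\la[v],[s(\xi)^{-1}v']\ra\,d\xi .
\end{equation}
Suppose that the original pairing has zero left kernel, and that $[v]$ lies in the left kernel of the new one. Then $v^\sharp=0$ by \eqref{eq:Pair}, and $[v]=[v^\sharp]=0$. The construction is symmetric in $\rho$ and $\rho'$, so the same holds for right kernels.

(iii) The first assertion follows from \eqref{eq:Pair}. Suppose that $v\in X$ has zero class in $\Phi(\rho)$. Then $v^\sharp$ vanishes in $\rho$, and hence in $X$. By (i), $v$ has zero class in $\Phi(X)$.

(iv) The functional $v\mapsto m_{v,v'}(\xi)$ is $(V,\xi)$-equivariant. So for a vector $v$ as in the statement, every $\mu_{v,v'}$ is supported at the trivial character. Then $\la xv,v'\ra$ is a polynomial in $x$, of degree at most $N_0$ by \eqref{eq:Growth}. Take $N=N_0+1$.
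\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Kill}]
For $j=1$ take $u=1$. Let $j>1$. The representation $\Phi(\rho)$ is paired by Lemma \ref{lem:Lift}(ii), so induction gives an element $u'\in\cU(\fp_{n-1})$ of the required form that kills it. Twisting by $\nu^{1/2}$ corresponds to an automorphism of $\cU(\fp_{n-1})$ that fixes $\fn_{n-1}$. So we may assume that $[u'v]=0$ for all $v\in\rho$.

Identify $\cU(\fv_n)$ with the polynomials on the real vector space $\widehat V$, so that $\ell\circ f=f(\xi)\ell$ for $(V,\xi)$-equivariant $\ell$. For large $M$ we can write
$$(\xi_{n-1}\bar\xi_{n-1})^M\Ad(s(\xi))u'=\sum_if_i(\xi)u_i,$$
where $u_i\in\cU(\fp_n)$ and the polynomials $f_i$ vanish outside $\Omega$. Put $u''=\sum f_iu_i\in\cU(\fp_n)$.

Let $\ell$ be a continuous $(V,\xi)$-equivariant functional on $\rho$. If $\xi\notin\Omega$, then $\ell\circ u''=0$. If $\xi\in\Omega$, then $\ell\circ u''$ is a multiple of $\ell\circ s(\xi)\circ u'\circ s(\xi)^{-1}$. This also vanishes, because $\ell\circ s(\xi)$ is $(V,\psi)$-equivariant. By Lemma \ref{lem:Lift}(iv), the element $u=(\xi_{n-1}\bar\xi_{n-1})^Nu''$ kills $\rho$. Evaluating the polynomial factors at $\psi$, we see that $u-u'$ lies in the right ideal generated by the $x-d\psi(x)$, $x\in\fv_n$. So $u$ has the required form.
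\end{proof}

\subsection{Self-duality (Proof of Lemma \ref{lem:Dual})}\label{subsec:PfDual}

Put $m=n-d$. By Lemma \ref{lem:Lift}(ii), $E^d(\pi)$ has a non-degenerate pairing with $\overline\Phi^{d-1}(\pi^\vee)$. A diagonal matrix that centralizes $G_m$ identifies the latter with $E^d(\pi^\vee)$. Both representations belong to $\cM(G_m)$, and $\pi^\vee\cong\pi^\iota$. Hence $E^d(\pi)^\vee\cong E^d(\pi^\iota)$, and it remains to prove that
\begin{equation}\label{eq:Iota}
E^d(\pi^\iota)\cong E^d(\pi)^\iota .
\end{equation}
This is an instance of root exchange; compare \cite{GGS}.

Let $W=F^m$, and let $f_1,\dots,f_d$ be the last $d$ basis vectors of $F^n$. For $1\le j\le d$, let $H_j$ be the unipotent radical of the parabolic subgroup that is block upper triangular for the ordered decomposition
$$Ff_1,\ \dots,\ Ff_{j-1},\ W\oplus Ff_j,\ Ff_{j+1},\ \dots,\ Ff_d .$$
The formula $\omega(u)=\theta(\sum_{i=1}^{d-1}u_{m+i,m+i+1})$ defines a character of each $H_j$, fixed by $G_m$. Let $Q_j$ be the space of Hausdorff $(H_j,\omega)$-coinvariants of $\pi$, and let $[v]_j$ denote the class of $v$ in it.

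We have $(H_1,\omega)=(Y^d,\psi)$. Compose $\iota$ with conjugation by a signed permutation matrix that reverses the $f_i$ and is the identity on $W$. For a suitable choice of signs, this automorphism takes $(H_1,\omega)$ to $(H_d,\omega)$. Therefore
\begin{equation}\label{eq:Q}
E^d(\pi)=\nu^{-(d-1)/2}\otimes Q_1,\qquad E^d(\pi^\iota)\cong\nu^{-(d-1)/2}\otimes Q_d^\iota .
\end{equation}

Fix $j<d$. Let $C=H_j\cap H_{j+1}$, $A=1+\Hom(Ff_{j+1},W)$ and $A'=1+\Hom(W,Ff_j)$. Then $H_j=C\rtimes A$ and $H_{j+1}=C\rtimes A'$, and $\omega$ is trivial on $A$ and on $A'$. View $a\in A$ as a column vector and $a'\in A'$ as a row vector. Their commutator lies in $C$, and $\omega([a',a])=\theta(a'\cdot a)$.

For $v\in\pi$ define a function $F_v:A'\to Q_j$ by $F_v(a')=[a'v]_j$. The action of $c\in C$ on $v$ multiplies $F_v$ by $\omega(c)$. The action of $a\in A$ multiplies it by $\theta(a'\cdot a)$, and the action of $A'$ translates it. In each seminorm, $F_v$ has polynomial growth of an order independent of $v$. Acting on $v$ by the Lie algebras of $A$ and $A'$, we conclude that $F_v$ is a Schwartz function that depends continuously on $v$. The same holds with the roles of $A$ and $A'$ interchanged. So the formulas
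$$[v]_{j+1}\mapsto\int_{A'}[a'v]_j\,da',\qquad [v]_j\mapsto\int_A[av]_{j+1}\,da$$
define continuous maps between $Q_{j+1}$ and $Q_j$. By Fourier inversion they are inverse to each other.

For $g\in G_m$, the map $a'\mapsto g^{-1}a'g$ multiplies the Haar measure of $A'$ by $\nu(g)$. Hence $Q_{j+1}\cong\nu^{-1}\otimes Q_j$, and so $Q_d\cong\nu^{-(d-1)}\otimes Q_1$. Since $\nu^\iota=\nu^{-1}$, substituting this in \eqref{eq:Q} gives \eqref{eq:Iota}. \qed

\appendix

\section{Examples}\label{app:Ex}

\subsection{The group $GL(2,\R)$}
A multisegment with one segment gives a finite-dimensional representation. A multisegment with two segments gives the generic constituent of a principal series. The rows $\{\nu^{1/2},\nu^{-1/2}\}$ and $\{\nu^{1/2}\operatorname{sgn},\nu^{-1/2}\operatorname{sgn}\}$ have the same support, and both give the discrete series of weight $2$. So, unlike in the $p$-adic case, different multisegments can give the same representation.

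\subsection{The group $GL(3,\R)$}
There are $14$ irreducible representations with infinitesimal character $\{1,0,-1\}$. The standard multisegments show that $4$ of them have partition $(3)$, $8$ have partition $(2,1)$, and $2$ have partition $(1,1,1)$.

For $a>a'$ in $\{1,0,-1\}$, let $a''$ be the third element. Let $\fm_{a,a'}$ consist of the segments $((a,0),(a',1))$ and $((a'',0))$, written in the coordinates $(a,b)$. Let $[a]$ be the generic representation of $G_1\times G_2$ whose first factor is $(a,1)$, and whose second factor has the two other $a$'s and both $b$'s equal to $0$. The generic part of $r_{(1,2)}(\zeta(\fm_{a,a'}))$ is $[a']-[a]$. By the key lemma it follows that
$$\zeta(\fm_{1,-1})=\zeta(\fm_{1,0})+\zeta(\fm_{0,-1})$$
modulo finite-dimensional representations. Thus $\zeta(\fm_{1,-1})$ contains both $Z(\fm_{1,0})$ and $Z(\fm_{0,-1})$, and both have partition $(2,1)$. Our choice is $Z(\fm_{1,-1})=Z(\fm_{0,-1})$.

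\subsection{Automorphic forms on $GL(2)$ over $\mathbb Q$}
The product $\nu^{3/2}\times\nu^{-3/2}$ is irreducible at all finite places. The subrepresentation given by Theorem \ref{thm:Socle} is generated by the holomorphic Eisenstein series of weight $4$. Its real component is a discrete series, whereas that of the isobaric sum is finite-dimensional.

If $\chi$ is a non-trivial Hecke character of finite order, then $\chi\nu^{1/2}\times\nu^{-1/2}$ is reducible at infinitely many places. By Theorem \ref{thm:Socle}, none of its constituents is a subrepresentation of $\cA_2$.

\end{document}
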